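# Secondary terms and improved error terms for cubic fields ordered by generalized discriminants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shankar and Thorne counted cubic fields ordered by $|D|^\alpha F^\beta$, where $DF^2$ is the discriminant and $D$ is the discriminant of the quadratic resolvent. We improve their error term by a power of $X$ for every $\alpha,\beta>0$ and obtain new lower order terms. In particular, we prove the conjectured secondary term of order $X^{5/18}$ for $S_3$-sextic fields. We also lower the error exponents in the two Davenport–Heilbronn theorems to $2/3-1/132$ and $2/3-1/267$. All results are unconditional.

## 1. Introduction

For a cubic field $K$ write $\operatorname{Disc}K=D(K)F(K)^2$, where $D(K)$ is a fundamental discriminant or $1$. For each place $v$ of $\mathbb Q$ let $\Sigma_v$ be a set of étale cubic $\mathbb Q_v$-algebras, containing all of them for almost all $v$. Let $\mathcal F(\Sigma)$ be the set of isomorphism classes of cubic fields with $K\otimes\mathbb Q_v\in\Sigma_v$ for all $v$. For $\alpha,\beta>0$ put
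$$N_{\alpha,\beta}(\Sigma;X)=\#\{K\in\mathcal F(\Sigma): D(K)\ne-3,\ |D(K)|^\alpha F(K)^\beta\le X\}.$$

### Previous results

When $\Sigma$ is given by splitting types, Shankar and Thorne [ST] found the leading term of $N_{\alpha,\beta}(\Sigma;X)$. They also found a secondary term of order $X^{5/(6\alpha)}$ when $\beta/\alpha>7/5$. Their error terms are
$$O\big(X^{\max(\frac2{\alpha+\beta},\frac2{3\alpha})+\epsilon}\big)\ \ (\alpha<\beta),\qquad o(X^{1/\alpha}\log X)\ \ (\alpha=\beta),\qquad O\big(X^{\max(\frac3{2\alpha+\beta},\frac2{3\beta})+\epsilon}\big)\ \ (\alpha>\beta).$$
The best results I know of in the classical special cases are as follows.

* **$S_3$-sextic fields.** The main term is due to Bhargava–Wood [BW] and Belabas–Fouvry [BF]. Taniguchi and Thorne [TT3] proposed a secondary term of order $X^{5/18}$. The best error term, $O(X^{2/7+\epsilon})$ [BTT, ST], is too large to detect it.
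* **Cubic fields by discriminant.** The main term is due to Davenport–Heilbronn [DH] and the secondary term to [BST, TT1]. Bhargava, Taniguchi and Thorne [BTT] obtained the error exponent $2/3$. Ahlquist [A] recently broke this barrier. His best unconditional exponent is $2/3-1/591$, using the Cureton–Thorner zero-free half-plane for Dedekind zeta functions. Under GRH he obtains $2/3-1/51$.
* **3-torsion in quadratic class groups.** The best exponent is $2/3$ [BTT]. Improving it is explicitly left open in [A].

### New results

By [BTT, Theorem 1.3], for each fixed $F$,
$$\#\{K\in\mathcal F(\Sigma):F(K)=F,\ |D(K)|\le Y\}=C_1(F)Y+C_2(F)Y^{5/6}+O_F(Y^{2/3+\epsilon}).\tag{1}$$
The constants are explicit Euler products, with $C_2(F)\le0$ and $C_2(F)\ll F^{-1/3+\epsilon}$. For fixed $D\neq-3$, the number of $K\in\mathcal F(\Sigma)$ with $D(K)=D$ and $F(K)\le Z$ is $C_3(D)Z+o(Z)$; see [CM, ST], or §6 below. Put
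$$\mathcal L_1(w)=\sum_F\frac{C_1(F)}{F^w},\qquad \mathcal L_2(w)=\sum_F\frac{C_2(F)}{F^w},\qquad \mathcal L_3(w)=\sum_{D\ne-3}\frac{C_3(D)}{|D|^w}.$$
The series $\mathcal L_2$ converges for $\Re w>2/3$. We show that $\mathcal L_1$ and $\mathcal L_3$ continue to $\Re w>3/4$, apart from poles at $w=1$ with a common residue: $\mathcal L_i(w)=\gamma/(w-1)+\gamma_i+O(w-1)$ for $i=1,3$.

**Theorem 1.** *Let*
$$\theta=\max\Big\{\frac{59}{89\alpha},\ \frac{236}{162\alpha+97\beta},\ \frac{29}{18\alpha+13\beta},\ \frac1{2\beta}\Big\}.\tag{2}$$
*If $\alpha\neq\beta$, then*
$$N_{\alpha,\beta}(\Sigma;X)=\mathcal L_1\Big(\frac\beta\alpha\Big)X^{\frac1\alpha}+\mathcal L_2\Big(\frac{5\beta}{6\alpha}\Big)X^{\frac5{6\alpha}}+\mathcal L_3\Big(\frac\alpha\beta\Big)X^{\frac1\beta}+O(X^{\theta+\epsilon}),\tag{3}$$
*where any term with exponent at most $\theta$ is omitted. If $\beta=2\alpha$, then $\theta$ may be replaced by $29/(44\alpha)$. If $\alpha=\beta$, then*
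$$N_{\alpha,\alpha}(\Sigma;X)=X^{1/\alpha}\Big(\frac\gamma\alpha\log X+\gamma_1+\gamma_3-\gamma\Big)+O\big(X^{\frac{29}{31\alpha}+\epsilon}\big).\tag{4}$$

For every $(\alpha,\beta)$ this error term is smaller than that of [ST] by a power of $X$. The term $X^{5/(6\alpha)}$ is detected for $\beta/\alpha>84/65$. The terms $X^{1/\alpha}$ and $X^{1/\beta}$ are both detected for $11/13<\beta/\alpha<9/8$.

**Theorem 2.** *The error term in (1) is $O_F(Y^{59/89+\epsilon})$.*

**Corollary 3.** *Fix the sign of the discriminant. Then the following hold, with constants depending on the problem and the sign.*

*(a) The number of Galois $S_3$-sextic fields with absolute discriminant at most $X$ is*
$$c_1X^{1/3}+c_2X^{5/18}+O(X^{29/106+\epsilon}),\qquad c_1=\mathcal L_1(4/3),\quad c_2=\mathcal L_2(10/9)<0.$$

*(b) The number of cubic fields whose ramified primes have product at most $X$ is*
$$c_1X\log X+c_2X+O(X^{29/31+\epsilon}).$$

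*(c) The number of cubic fields with absolute discriminant at most $X$ is*
$$c_1X+c_2X^{5/6}+O(X^{2/3-1/132+\epsilon}).$$

*(d) Summing over fundamental discriminants of the given sign,*
$$\sum_{|D|\le X}\#\mathrm{Cl}(\mathbb Q(\sqrt D))[3]=c_1X+c_2X^{5/6}+O(X^{2/3-1/267+\epsilon}).$$

We allow arbitrary local conditions at finitely many places. Unlike [ST], we do not track the dependence on them: implied constants may depend on $\alpha,\beta,\Sigma,\epsilon$.

### Method

A reflection identity exchanges total ramification with Artin characters (§2). It lets us write the counting series as a Möbius sum of series $L_{m,n}$ that are close to Shintani zeta functions. This is a symmetric form of the discriminant-reducing sieve of [BST, BTT]. Small $m,n$ are treated by Landau's method (§3).

For large $m,n$ we use cancellation in Artin characters. Ahlquist [A] used such cancellation in the tail of the sieve, deriving it from information on zeros. We derive it from a large sieve (§4), and reflection allows us to apply it to whichever variable is longer. No information on zeros is needed.

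**Notation.** We write $n\sim N$ for $N\le n<2N$, and $\tau$ for the divisor function. The small number $\epsilon>0$ may change from line to line.

For $L(s)=\sum b_nn^{-s}$ put $L[X]=\sum_{n\le X}b_n$. Fix a smooth $\eta\ge0$ supported on $[-1,1]$ with integral $1$, and let $\tilde\eta(z)=\int\eta(u)\exp(zu)\,du$. For $T\ge1$ put
$$L[X]_T=\int L[X\exp(u/T)]\,\eta(u)\,du=\frac1{2\pi i}\int_{(2)}L(s)\,\tilde\eta(s/T)\,X^s\,\frac{ds}s.\tag{5}$$

## 2. Reflection

### 2.1. Setup

By splitting $\Sigma$ into finitely many pieces, we may assume there is a finite set $S\supseteq\{\infty,2,3\}$ such that $\Sigma_v$ is a single algebra for $v\in S$, with no condition elsewhere.

Let $K$ be an étale cubic $\mathbb Q$-algebra. We use the following notation.

* $\phi(K)$ is $1$ if $K\otimes\mathbb Q_v\cong\Sigma_v$ for all $v\in S$, and $0$ otherwise.
* $d(K)$ and $f(K)$ are the products of the primes outside $S$ that are partially and totally ramified in $K$, respectively.
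* $\rho_K$ is the Galois representation with $L(s,\rho_K)=\zeta_K(s)/\zeta(s)$.
* $\lambda_K$ is the multiplicative function supported on squarefree integers prime to $S$ and to $\operatorname{Disc}K$, with $\lambda_K(p)=\operatorname{tr}\rho_K(\mathrm{Frob}_p)\in\{2,0,-1\}$.

If $\phi(K)=1$, then $D(K)=\delta\,d(K)$ and $F(K)=F_Sf(K)$, where $\delta$ and $F_S$ depend only on $\Sigma$. After rescaling $X$ we may therefore take $\alpha=1$ and order fields by $df^\beta$.

From now on $C_i$ and $\mathcal L_i$ are defined with $d,f$ in place of $|D|,F$. Each term of (3) is compatible with this rescaling. So is the main term of (4), since it is the limit of the sum of the first and third terms of (3) as $\beta\to\alpha$. For squarefree $f$ prime to $S$, [BTT, Theorem 1.3] gives
$$C_1(f)=\frac12\prod_{v\in S}\frac1{|\operatorname{Aut}\Sigma_v|}\prod_{p\in S\text{ or }p\mid f}\Big(1-\frac1p\Big)\prod_{\text{other }p}\Big(1-\frac1{p^2}\Big).\tag{6}$$

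Call $d\geq1$ *admissible* if it is squarefree and prime to $S$, and $\delta d$ lies in the square class of $\operatorname{Disc}\Sigma_v$ for all $v\in S$. The last condition selects a proportion $2^{-|S|}$ of the reduced residue classes to a fixed modulus. For admissible $d$ define
$$a(d;m,n)=\sum_{\substack{\operatorname{Disc}K\in\delta d\,\mathbb Q^{\times2}\\ f(K)=m}}\frac{\phi(K)\lambda_K(n)}{|\operatorname{Aut}K|},\tag{7}$$
where $K$ runs over étale cubic algebras. This array, and those defined below, are set to zero for other $d$.

For $p\notin S$ we use four functions of an étale cubic $\mathbb Q_p$-algebra. Let $\mathbf u,\mathbf r,\mathbf t$ be the indicators of being unramified, partially ramified and totally ramified. Let $\boldsymbol\ell$ equal $2,0,-1$ on the split, partially split and inert algebras, and $0$ on ramified algebras.

### 2.2. The identity

The next lemma is a symmetric form of formulas in [CM, CT, ST]. Its proof follows O'Dorney's Poisson summation method [O].

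**Lemma 4.** *There is a function $\phi^*(E)$, depending only on $(E\otimes\mathbb Q_v)_{v\in S}$, such that for admissible $d$,*
$$a(d;m,n)=\sum_{\substack{\operatorname{Disc}E\in-3\delta d\,\mathbb Q^{\times2}\\ f(E)=n}}\frac{\phi^*(E)\lambda_E(m)}{|\operatorname{Aut}E|}.\tag{8}$$
*If an algebra $E$ in this sum is not a field, then $\phi^*(E)=\prod_{v\in S}2/|\operatorname{Aut}\Sigma_v|$.*

*Proof.* Both sides vanish unless $dmn$ is squarefree and prime to $S$, so assume this. Let $M$ be $\mathbb Z/3$ twisted by the quadratic character of $\delta d$. Its Tate dual $M^*$ is the twist by the character of $-3\delta d$.

Let $k$ be $\mathbb Q$ or $\mathbb Q_v$. Since $S_3=\mathbb Z/3\rtimes\{\pm1\}$, the set $H^1(k,M)/\pm1$ classifies étale cubic $k$-algebras of discriminant class $\delta d$. An algebra $K$ comes from $2|H^0(k,M)|/|\operatorname{Aut}K|$ classes. The zero class gives the unique algebra that is not a field.

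Let $\psi_v$ be functions on $H^1(\mathbb Q_v,M)$, almost all equal to the indicator of the unramified classes. Using the local Tate pairing, put
$$\hat\psi_v(c^*)=\frac1{|H^0(\mathbb Q_v,M)|}\sum_c\psi_v(c)\langle c,c^*\rangle.$$
Then
$$\frac1{|H^0(\mathbb Q,M)|}\sum_{c\in H^1(\mathbb Q,M)}\prod_v\psi_v(c)=\frac1{|H^0(\mathbb Q,M^*)|}\sum_{c^*\in H^1(\mathbb Q,M^*)}\prod_v\hat\psi_v(c^*).\tag{9}$$
Indeed, take a large finite set of places. By Poitou–Tate duality, the global classes for $M$ and $M^*$ unramified outside this set have images in the products of the local groups that are exact annihilators. Finite Poisson summation gives (9) up to a factor independent of the $\psi_v$ at these places. The Greenberg–Wiles formula is (9) for indicators of subgroups, so the factor is $1$. See [NSW, §§8.6–8.7].

Take $\psi_v$ to be the indicator of $\Sigma_v$ for $v\in S$. Take $\psi_p=1$ for $p\mid d$, $\psi_p=\mathbf t$ for $p\mid m$, $\psi_p=\boldsymbol\ell$ for $p\mid n$, and $\psi_p=\mathbf u$ otherwise.

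For $p\notin S$ we have $|H^1(\mathbb Q_p,M)|=|H^0(\mathbb Q_p,M)|\,|H^0(\mathbb Q_p,M^*)|$. If $p\mid d$, these groups are trivial. If $p\nmid d$, the unramified subgroup has order $|H^0(\mathbb Q_p,M)|$, and its annihilator is the unramified subgroup for $M^*$. Moreover
$$\mathbf t=1-\mathbf u,\qquad \boldsymbol\ell=|H^0(\mathbb Q_p,M)|\,1_0-\mathbf u,$$
where $1_0$ is the indicator of zero. Hence $\hat{\mathbf u}=\mathbf u$, $\hat{\mathbf t}=\boldsymbol\ell$ and $\hat{\boldsymbol\ell}=\mathbf t$.

For $v\in S$ the function $\hat\psi_v$ is even and independent of the admissible $d$, and $\hat\psi_v(0)=2/|\operatorname{Aut}\Sigma_v|$. Now (9) gives (8) with $\phi^*=\prod_{v\in S}\hat\psi_v$. ∎

Take $n=1$ in (8) and sum over all choices of $(\Sigma_v)_{v\in S}$. There are $O(Y)$ étale cubic algebras of discriminant $O(Y)$ by [DH], so
$$\#\{K:d(K)\le Y,\ f(K)=m\}\ll\tau(m)Y.\tag{10}$$

A non-field occurs in (7) only when $m=1$; call its contribution $b(d;n)$. A non-field occurs in (8) only when $n=1$; call its contribution $b^*(d;m)$. Define
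$$a^\circ(d;m,n)=a(d;m,n)-1_{m=1}\,b(d;n)-1_{n=1}\,b^*(d;m).$$
We will use the following property repeatedly.

> **(R)** If $n>1$, then $a^\circ(d;m,n)$ is the sum (7) restricted to fields. If $m>1$, it is the sum (8) restricted to fields.

By (10) we also have the trivial bound $\sum_{d\le Y}|a^\circ(d;m,n)|\ll(mn)^\epsilon Y$.

### 2.3. Two one-variable estimates

**Lemma 5.** *For all $Y>0$,*
$$\sum_{d\le Y}b^*(d;m)=C_1(m)Y+O\big(m^\epsilon\min(Y,m^{1/4}Y^{1/2})\big).$$
*The same holds for $b$, with another constant in place of $C_1(m)$.*

*Proof.* We may assume $m$ is squarefree and prime to $S$. For admissible $d>1$ prime to $m$,
$$b^*(d;m)=\frac12\prod_{v\in S}\frac2{|\operatorname{Aut}\Sigma_v|}\sum_{g\mid m}\Big(\frac{-3\delta d}g\Big).$$
The term $d=1$ is absorbed by the error. Our sum is thus a combination of $O(\tau(m))$ sums $\sum_{d\le Y}\mu^2(d)\chi(d)$, with $\chi$ of modulus $O(m)$.

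By Pólya–Vinogradov, $\sum_{d\le y}\chi(d)=c_\chi y+O(m^\epsilon\min(y,m^{1/2}))$ for all $y>0$, where $c_\chi=0$ unless $\chi$ is principal. Insert $\mu^2(d)=\sum_{j^2\mid d}\mu(j)$ and sum over all $j$ to get the stated error. Only $g=1$ contributes to the main term, and its contribution is (6). The proof for $b$ is the same. ∎

Comparing Lemma 5 with (1), the linear terms cancel, and for each fixed $f$,
$$\sum_{d\le Y}a^\circ(d;f,1)=C_2(f)Y^{5/6}+O_f(Y^{2/3+\epsilon}).\tag{11}$$

**Lemma 6.** *Let $E$ be an étale cubic algebra and $C=|\operatorname{Disc}E|$. For $m,Z\ge1$,*
$$\sum_{f\le Z,\ (f,m)=1}\lambda_E(f)=Z\,P_{E,m}(\log Z)+O\big(C^{1/4}Z^{1/2}(CmZ)^\epsilon\big).$$
*The polynomial $P_{E,m}$ is zero if $E$ is a field, linear if $E=\mathbb Q^3$, and constant otherwise.*

*Proof.* Let $L(s)=L(s,\rho_E)$. We claim that for all $y>0$,
$$L[y]=\operatorname{Res}_{s=1}\frac{L(s)y^s}s+O(C^{1/4+\epsilon}y^{1/2+\epsilon}).$$
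For $y\le C^{1/2}$ this follows by bounding the sum and the residue trivially. Otherwise take $T=y^{1/2}C^{-1/4}$. The divisor bound gives $L[y]-L[y]_T\ll y^{1+\epsilon}/T$. Shift (5) to $\Re s=\epsilon$, where convexity gives $L(s)\ll(C(1+|s|)^2)^{1/2+\epsilon}$. The shifted integral is $O(C^{1/2}Ty^{O(\epsilon)})$, which proves the claim.

Comparing Euler products gives $\sum_{(f,m)=1}\lambda_E(f)f^{-s}=L(s)\sum h(j)j^{-s}$ with $\sum|h(j)|j^{-1/2-\epsilon}\ll(Cm)^\epsilon$. Convolving the claim with $h$ proves the lemma. ∎

## 3. An average estimate from Shintani zeta functions

Fix $\sigma\in(3/5,5/8)$. For an ordinary Dirichlet series $L$ define
$$\|L\|=\inf_{c,c'}\ \sup_{X>0}\ X^{-\sigma}\big|L[X]-cX-c'X^{5/6}\big|.$$
If this is finite, then $c,c'$ are unique, and taking $X=1/4$ and $X=1/2$ shows $|c|+|c'|\ll\|L\|$. Hence $\|\sum L_j\|\le\sum\|L_j\|$ for any sum in which only finitely many $L_j$ contribute to each coefficient. Also $\|j^{-s}L\|=j^{-\sigma}\|L\|$.

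Put
$$L_{m,n}(s)=\sum_{d,m',n'\ge1}\frac{a(d;mm',nn')}{d^s(m'n')^{2s}},$$
and define $L^\circ_{m,n}$ in the same way from $a^\circ$.

**Proposition 7.** $\displaystyle\sum_{mn\le Q}\|L^\circ_{m,n}\|\ll_{\sigma,\epsilon}Q^{7/5+\epsilon}$.

In the proof, $q$ is squarefree and prime to $S$, and $\epsilon$ is small in terms of $\sigma$. We use three known facts.

**(F1)** Cubic rings correspond to $\mathrm{GL}_2(\mathbb Z)$-orbits on the lattice $V(\mathbb Z)$ of binary cubic forms. The correspondence preserves discriminants, automorphism groups and splitting types modulo $p$ (Delone–Faddeev; see [BST]).

**(F2)** The orders $R$ of an étale cubic algebra $K$ satisfy, Euler factor by Euler factor,
$$\sum_R[\mathcal O_K:R]^{-s}=\frac{\zeta_K(s)}{\zeta_K(2s)}\zeta(2s)\zeta(3s-1)$$
(Datskovsky–Wright [DW]).

**(F3)** For an invariant function $\Phi$ on $V(\mathbb Z/N)$, let $\xi(s,\Phi)=\sum_R\Phi(R)|\operatorname{Aut}R|^{-1}|\operatorname{Disc}R|^{-s}$, summed over cubic rings whose discriminant has the sign of $\delta$. This function is holomorphic apart from possible simple poles at $1$ and $5/6$, and has polynomial growth in vertical strips. It satisfies
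$$\xi(1-s,\Phi)=N^{4s}\sum_\pm\Gamma_\pm(s)\,\xi^*_\pm(s,\hat\Phi).$$
Here $\hat\Phi(y)=N^{-4}\sum_z\Phi(z)\exp(2\pi i[z,y]/N)$. The $\xi^*_\pm$ are the analogous series for the dual lattice, which embeds equivariantly in $V(\mathbb Z)$ with index $9$. Each $\Gamma_\pm(s)$ has the form
$$AB^s\,\Gamma(s)^2\,\Gamma(s-\tfrac16)\,\Gamma(s+\tfrac16)\sin(j\pi s),$$
with absolute constants $A,B>0$ and $j\in\{1,2\}$ (Shintani, F. Sato; see [TT2, §4]).

### Step 1: an average of gcds

Let
$$G(q)=\sum_R\frac{\gcd(q^2,\operatorname{Disc}R)}{|\operatorname{Disc}R|^{1+\epsilon}},$$
summed over all cubic rings of nonzero discriminant. Clearly $G(q')\le G(q)$ if $q'\mid q$. We claim
$$\sum_{q\le Q}G(q)\ll Q^{1+\epsilon}.\tag{12}$$

Let $g$ be squarefree and prime to $S$. If $R\subseteq\mathcal O_K$ and $g^2\mid\operatorname{Disc}R$, then $g=g_1g_2$ with $g_1\mid[\mathcal O_K:R]$ and $g_2\mid f(K)$. The series in (F2) is majorized coefficientwise by $\zeta(s)^3\zeta(3s-1)$. With (10) this gives
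$$\sum_{g^2\mid\operatorname{Disc}R}|\operatorname{Disc}R|^{-1-\epsilon/2}\ll g^{-2+\epsilon}.$$
For an integer $\Delta\neq0$, write $\gcd(q^2,\Delta)=g^2h$ with $gh\mid q$. At most $Q/(gh)$ values $q\le Q$ give a particular pair $(g,h)$. Thus
$$\sum_{q\le Q}\gcd(q^2,\Delta)\le Q\,\tau(|\Delta|)\sum_{g\le Q,\ g^2\mid\Delta}g.$$
These two bounds prove (12).

### Step 2: Fourier transforms

Let $p\notin S$. For $z\in V(\mathbb F_p)$ and $j=1,2,3$, let $\omega_j(z)$ count the points of $\mathbb P^1(\mathbb F_p)$ at which $z$ vanishes to order at least $j$. The forms vanishing to order at least $j$ at a given point make up a subspace of codimension $j$. Under the pairing
$$[z,y]=z_4y_1-\tfrac13z_3y_2+\tfrac13z_2y_3-z_1y_4,$$
its annihilator is the corresponding subspace for $4-j$. Hence $\hat\omega_j=p^{-j}\omega_{4-j}$. Put
$$\Theta_p=\omega_3-p1_0,\qquad\Psi_p=\omega_2-\omega_3,\qquad\Lambda_p=\omega_1-1-\Psi_p-p1_0.$$
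Thus $\Theta_p$ indicates the forms that are zero or have a triple root, and $\Psi_p$ indicates those with a double and a simple root. The function $\Lambda_p$ equals $\omega_1-1$ on nonsingular forms and vanishes on singular ones. We have
$$\hat\Theta_p=p^{-3}(\omega_1-1),\qquad\hat\Psi_p=p^{-2}\omega_2-p^{-3}\omega_1,\qquad\hat\Lambda_p=p^{-1}\Theta_p-\hat\Psi_p-p^{-3}.$$
Since $\Theta_p(y)=1$ implies $p^2\mid\operatorname{Disc}y$, all three transforms are $O(p^{-3}\gcd(p^2,\operatorname{Disc}y))$ at $y\in V(\mathbb Z)$.

### Step 3: Landau's method

Let $\Phi_S(R)$ indicate that $R\otimes\mathbb Z_p$ is the maximal order of $\Sigma_p$ for every prime $p\in S$. This is a congruence condition to a fixed modulus $N_S$. For $q=men$ put $\Phi=\Phi_S\Theta_m\Psi_e\Lambda_n$, where subscripts are extended multiplicatively. Put $\xi=\xi(\cdot,\Phi)$ and
$$H=q^{1+5\epsilon}G(q),\qquad X_0=qm^2e.$$
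We will show that
$$\|\xi\|\ll HX_0^{\epsilon-\sigma}.\tag{13}$$

The function $\Phi$ is supported where $m^2e\mid\operatorname{Disc}$. By this observation, Step 2 and the Chinese remainder theorem,
$$\sum_R\frac{|\Phi(R)|}{|\operatorname{Disc}R|^{1+\epsilon}}\ll\frac H{X_0},\qquad(N_Sq)^{4+4\epsilon}\sum_y\frac{|\hat\Phi(y)|}{|\operatorname{Disc}y|^{1+\epsilon}}\ll H,\tag{14}$$
where $y$ runs over the nondegenerate orbits in the dual lattice.

Shift (5) to the line $s=-\epsilon+it$, apply (F3), and integrate term by term. By Stirling's formula, for $|t|\ge1$,
$$\Gamma_\pm(1-s)/s=A'|t|^{1+4\epsilon}\exp(-4it\log|t|+iB't)+O(|t|^{4\epsilon}).$$
Here $B'$ is real, and $A'$ may depend on the sign of $t$ or be zero. The phase has second derivative $-4/t$, whatever linear function is added to it. By the second derivative test and the rapid decay of $\tilde\eta$, each integral is $O(T^{3/2+4\epsilon})$, uniformly in the term. Hence, for $X\geq1/3$ and $T\ge1$,
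$$\xi[X]_T=c\,\tilde\eta\big(\tfrac1T\big)X+c'\,\tilde\eta\big(\tfrac5{6T}\big)X^{5/6}+c''+O(HT^{3/2+4\epsilon}),\tag{15}$$
with $c,c',c''$ independent of $X$ and $T$.

Take $T=1$ and $X=X_0,2X_0,4X_0$. The left side of (15) is then $O(HX_0^\epsilon)$ by (14). Solving these three linear equations gives
$$|c|X_0+|c'|X_0^{5/6}+|c''|\ll HX_0^\epsilon.$$
For $X\le X_0$, this and (14) give
$$\xi[X]=cX+c'X^{5/6}+O\big(HX_0^\epsilon(X/X_0)^\sigma\big).\tag{16}$$

For $X>X_0$ take $T=(X/X_0)^{2/5}$. By (15), both values $\xi[X\exp(\pm1/T)]_T$ are given by the right side of (16). If the coefficients of $\xi$ are nonnegative, then $\xi[X]$ lies between these two values, and (16) follows.

In general let $\Phi^+=\tau(n)\Phi_S\Theta_m\Psi_e\ge|\Phi|$. At its own level $N_Sme$, this function satisfies (14), and hence (15), with the same $H$ and $X_0$. Since (15) is linear, the argument applies to the nonnegative functions $\Phi^+$ and $\Phi^++\Phi$. Subtracting gives (16) for $\Phi$, and so (13).

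### Step 4: local identities

Let $p\notin S$ and $x=p^{-2s}$. For an invariant function $\Phi_p$ modulo $p$, define a function of the étale cubic algebra $K_p$ by
$$J(\Phi_p)=x^{\mathbf t(K_p)}\sum_{R\subseteq\mathcal O_{K_p}}\Phi_p(R)\,[\mathcal O_{K_p}:R]^{-2s},$$
the sum being over orders. Put
$$J_0=J(1),\qquad J_1=x^{-1}J(\Theta_p),\qquad J_2=J(\Psi_p),\qquad J_3=J(\Lambda_p).$$
Grouping rings by their étale algebras gives
$$(|\delta|F_S^2m^2)^s\,\xi(s,\Phi)=\sum_K\frac{\phi(K)}{|\operatorname{Aut}K|\,d(K)^s}\prod_{p\mid m}J_1\prod_{p\mid e}J_2\prod_{p\mid n}J_3\prod_{p\nmid q,\ p\notin S}J_0.\tag{17}$$
This is an ordinary Dirichlet series. By (13), its norm is
$$\ll q^{O(\epsilon)}G(q)\,(mn)^{2/5}e^{-1/5}.\tag{18}$$

The only order that can be nonsingular modulo $p$ is the maximal order of an unramified algebra. Therefore
$$\boldsymbol\ell=J_3,\qquad\mathbf u=J_0-xJ_1-J_2.$$
We also have
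$$J_0=\frac{(1+x^2)\mathbf u+(1+x)\mathbf r+x\mathbf t+x\boldsymbol\ell}{(1-x)(1-px^3)},\qquad J_2=\frac{\mathbf r+x(\mathbf u+\boldsymbol\ell)}{1-x}.$$
The first formula is (F2) for the five splitting types.

For the second, $\Psi_p(R)=1$ means that $R=\mathbb Z_p\times R'$, with $R'$ a quadratic order of discriminant divisible by $p$. A quadratic étale algebra has exactly one order of each index $p^j$. If $K_p$ is partially ramified, every $j\ge0$ occurs. If it is unramified, there are $\mathbf u+\boldsymbol\ell$ ways to split off $\mathbb Q_p$, and $j\ge1$.

Put $\mathbf w=\mathbf u+\mathbf r+x\mathbf t+x\boldsymbol\ell$. Solving the relations above gives
$$\begin{aligned}
\mathbf r&=(1-x)J_2-x\mathbf u-x\boldsymbol\ell,\\
\mathbf t&=(1-x)(J_1-J_2-px^2J_0)+x\boldsymbol\ell,\\
\mathbf w&=(1-x)(1-px^3)J_0-x^2\mathbf u-x\mathbf r.
\end{aligned}$$

In accordance with (18), assign the costs $1,\ p^{2/5},\ p^{-1/5},\ p^{2/5}$ to $J_0,J_1,J_2,J_3$. Assign the cost $p^{-6/5}\ge p^{-2\sigma}$ to $x$. Extend costs to linear combinations by taking absolute values of coefficients. Then $\mathbf u$ and $\mathbf r$ cost $O(1)$, while $\mathbf t$ and $\boldsymbol\ell$ cost $O(p^{2/5})$. The difference $\mathbf w-J_0$ is divisible by $x$ and costs $O(p^{-6/5})$.

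### Step 5: proof of Proposition 7

We may assume $mn$ is squarefree and prime to $S$. By (7),
$$L_{m,n}(s)=\sum_K\frac{\phi(K)}{|\operatorname{Aut}K|\,d(K)^s}\prod_{p\mid m}\mathbf t\prod_{p\mid n}\boldsymbol\ell\prod_{p\nmid mn,\ p\notin S}\mathbf w.$$
Write $\mathbf w=J_0+(\mathbf w-J_0)$ and expand into series of the form (17). Let $k$ be the product of the primes at which $\mathbf w-J_0$ is chosen. Those terms carry a factor $k^{-2s}$, so only finitely many contribute to any coefficient. By (18) and the cost bounds,
$$\|L_{m,n}\|\ll(mn)^{2/5}\sum_k(mnk)^{O(\epsilon)}k^{-6/5}G(mnk).$$
By (12), the terms with $mn\le Q$ and $k\sim k_0$ total $O(Q^{7/5+O(\epsilon)}k_0^{-1/5+O(\epsilon)})$. Summing over dyadic $k_0$ proves the required bound for $L_{m,n}$.

By Lemma 5, the series $\sum_db(d;j)d^{-s}$ and $\sum_db^*(d;j)d^{-s}$ have norm $\ll j^{(1-\sigma)/2+\epsilon}\ll j^{1/5}$. Hence
$$\|L_{m,n}-L^\circ_{m,n}\|\ll(mn)^{1/5}\sum_jj^{1/5-2\sigma}\ll(mn)^{1/5}.$$
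This completes the proof. ∎

## 4. A large sieve

We use the duality argument of Duke and Kowalski [DK], together with positivity of Rankin–Selberg coefficients as in [LP]. Fixing the totally ramified primes lowers the conductors of the tensor products.

**Proposition 8.** *Fix an integer $k\ge1$. Let $\mathcal K$ be the set of cubic fields with $d(K)\le Y$ and $f(K)=m$. Let $n_1,\dots,n_J$ be positive integers at most $N$, no value occurring more than $B$ times, and let $|c_j|\le1$. Then*
$$\sum_{K\in\mathcal K}\max_{J'\le J}\Big|\sum_{j\le J'}c_j\lambda_K(n_j)\Big|\ll B(BYNm)^\epsilon\big(Y^{1-\frac1{2k}}N+Y^{1+\frac1k}m^{\frac1{2k}}N^{\frac12}\big).$$

*Proof.* We suppress factors $(BYNm)^\epsilon$. By (10), $|\mathcal K|\ll Y$. We first show that for arbitrary complex numbers $a_n$,
$$\sum_{K\in\mathcal K}\Big|\sum_{n\le N}a_n\lambda_K(n)\Big|^2\ll(N+Y^3m)\sum|a_n|^2.\tag{19}$$

Put $\psi_K(p^j)=\operatorname{tr}\rho_K(\mathrm{Frob}_p^j)$ if $p\notin S$ is unramified in $K$, and $\psi_K(p^j)=0$ otherwise. Define
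$$\sum_n\frac{\nu_{K,K'}(n)}{n^s}=\exp\sum_{p,j}\frac{\psi_K(p^j)\psi_{K'}(p^j)}{jp^{js}}.$$
Expanding the exponential shows that each matrix $(\nu_{K,K'}(n))_{K,K'}$ is positive semidefinite. For squarefree $n$ its entries are $\lambda_K(n)\lambda_{K'}(n)$. Therefore, for any complex $z_K$,
$$\sum_{n\le N}\Big|\sum_Kz_K\lambda_K(n)\Big|^2\ll\sum_{K,K'}z_K\bar z_{K'}\sum_n\nu_{K,K'}(n)\exp(-n/N).$$
If $K=K'$, the inner sum is $\ll N$ by the divisor bound.

Suppose $K\ne K'$. The Dirichlet series is $L(s,\rho_K\otimes\rho_{K'})$ with the Euler factors at $S$ and at the primes dividing $d(K)d(K')m$ removed. The self-dual representations $\rho_K$ and $\rho_{K'}$ have no common constituent, so their tensor product has no trivial constituent. It factors through a subgroup of $S_3\times S_3$, which is supersolvable and hence monomial. Its $L$-function is therefore a product of entire Hecke $L$-functions.

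At a prime dividing $d(K)d(K')$, a generator of tame inertia has eigenvalues $1,1,-1,-1$ on the tensor product. At a prime dividing $m$, they are $1,1,\zeta_3,\zeta_3^2$. So the conductor is $O(Y^4m^2)$. Mellin inversion and the convexity bound on $\Re s=\epsilon$ show that the inner sum is $\ll Y^2m$.

The whole expression is thus $\ll(N+Y^3m)\sum|z_K|^2$, and (19) follows by duality.

Now suppose $|a_n|\le1$ and put $U_K=\sum_{n\le N}a_n\lambda_K(n)$. Expand $U_K^k$, and write each product of $k$ squarefree integers as $gh$, with $g$ squarefull and $h$ squarefree and prime to $g$. This gives
$$|U_K|^k\ll\sum_{\substack{g\le N^k\\ g\text{ squarefull}}}\Big|\sum_{h\le N^k/g}a_{g,h}\lambda_K(h)\Big|,$$
with $a_{g,h}\ll N^\epsilon$ independent of $K$. The sum of $g^{-1/2}$ over these $g$ is $O(\log 2N)$. So Minkowski's inequality and (19) give
$$\sum_K|U_K|^{2k}\ll(N^k+Y^3m)N^k.$$
By Hölder's inequality, $\sum_K|U_K|$ satisfies the stated bound with $B=1$.

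Finally, detect $j\le J'$ with additive characters. The maximum in the statement is at most
$$\int_{-1/2}^{1/2}\min(J,|u|^{-1})\Big|\sum_{j\le J}c_j\exp(2\pi iju)\lambda_K(n_j)\Big|\,du.$$
Group equal values of $n_j$ and apply the bound just proved. This loses a factor $O(B\log2J)$, and $J\le BN$. ∎

## 5. The sieve

Recall that $\alpha=1$. Let $\theta$ be given by (2). Angle brackets around a multiple of a power of $X$ mean that the term is omitted if its exponent is at most $\theta$.

**Proposition 9.** *We have*
$$\sum_{df^\beta\le X}a^\circ(d;f,1)=\big\langle\mathcal L_2(5\beta/6)X^{5/6}\big\rangle+O(X^{\theta+\epsilon}).$$
*For $\beta=2$ the error is $O(X^{29/44+\epsilon})$. Moreover,*
$$\sum_{d\le X}a^\circ(d;1,1)=C_2(1)X^{5/6}+O(X^{59/89+\epsilon}).\tag{20}$$

*Proof.* Möbius inversion gives
$$\sum_d\frac{a^\circ(d;f,1)}{d^s}=\sum_{m,n}\frac{\mu(m)\mu(n)}{(mn)^{2s}}L^\circ_{fm,n}(s).$$
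Our sum is therefore $\sum_{Z,Q}A_{Z,Q}(X)$, where $Z,Q\in\{1,2,4,\dots\}$ and
$$A_{Z,Q}(X)=\sum_{f\sim Z}\ \sum_{mn\sim Q}\mu(m)\mu(n)\,L^\circ_{fm,n}\Big[\frac X{f^\beta m^2n^2}\Big].$$
Fix $Z,Q$ and write $A=A_{Z,Q}$. Put
$$X_1=Z^\beta Q^2,\qquad Y=X/X_1,\qquad P=ZQ.$$
Then $A(X)=0$ for $X<X_1$. In Steps 1–3 we assume $X\ge X_1$. All bounds are uniform in $Z$ and $Q$.

**Step 1: an asymptotic formula.** By Proposition 7 with $\sigma$ close to $3/5$, there are constants $c,c'$, depending on $Z$ and $Q$, such that
$$A(X)=cX+c'X^{5/6}+O(X^\epsilon\mathcal E),\qquad\mathcal E=Y^{3/5}P^{7/5}.\tag{21}$$

**Step 2: two upper bounds.** We claim that
$$A(X)\ll X^\epsilon\big(Y^{15/16}P+Y^{9/8}P^{25/32}\big),\tag{22}$$
$$A(X)\ll X^\epsilon\,Y^{5/4}Z^{1/2}Q^{3/2}.\tag{23}$$
Expand the definition of $L^\circ$, and rename $mm'$ and $nn'$ as $m$ and $n$. Then
$$A(X)=\sum_{f\sim Z}\ \sum_{df^\beta m^2n^2\le X}\mu_Q(m,n)\,a^\circ(d;fm,n),$$
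where $|\mu_Q(m,n)|\le\tau(m)\tau(n)$, and $\mu_Q(m,n)=0$ unless $mn\ge Q$.

Split into dyadic ranges $m\sim M$, $n\sim N$. Put $h=MN/Q>1/4$, $Y_1=Y/h^2$ and $P_1=ZMN=hP$. In this range $d\le Y_1$, so we may assume $Y_1\ge1$.

For (22), the trivial bound suffices if $P_1=1$. Otherwise let $U\le W$ be the numbers $ZM$ and $N$ in increasing order, so that $W\ge2$. There are two cases.

* If $W=N$, fix $f$ and $m$. By (R), we may use (7) restricted to fields, and sum over $n$.
* If $W=ZM$, fix $n$. By (R), we may use (8) restricted to fields, and sum over the pairs $(f,m)$, listed in increasing order of $f^\beta m^2$.

In both cases the inequality $df^\beta m^2n^2\le X$ selects an initial segment for each field. Proposition 8 with $k=8$ and $B\ll X^\epsilon$ bounds the contribution by
$$X^\epsilon U\big(Y_1^{15/16}W+Y_1^{9/8}U^{1/16}W^{1/2}\big)\le X^\epsilon\big(Y_1^{15/16}P_1+Y_1^{9/8}P_1^{25/32}\big).$$
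This decreases with $h$, which proves (22).

For (23), if $Z=1$ use the trivial bound $X^\epsilon Y_1MN$. If $Z\ge2$, use (8) restricted to fields, and fix $m$, $n$ and $E$. By (10) there are $O(X^\epsilon Y_1MN)$ such triples, and $|\operatorname{Disc}E|\ll Y_1N^2$. The variable $f$ runs over an interval, and $\lambda_E(fm)=\lambda_E(m)\lambda_E(f)1_{(f,m)=1}$. By Lemma 6 the sum over $f$ is $O(X^\epsilon Y_1^{1/4}N^{1/2}Z^{1/2})$.

In either case the contribution is $O(X^\epsilon Y_1^{5/4}(MN)^{3/2}Z^{1/2})$. This decreases with $h$, which proves (23).

**Step 3: if $\mathcal E\gg X^\theta$, then $A(X)\ll X^{\theta+\epsilon}$.** Put $D=YQ^2$, so that $X=DZ^\beta$, and let
$$B_1=(DZ^2)^{59/89},\qquad B_2=D^{17/24}Z^{5/4},\qquad B_3=D^{5/4}Z^{1/2}.$$
The vectors $(89,0)$, $(162,97)$, $(18,13)$, $(0,2)$ divide the quadrant of points $(\log D,\log Z)$ into three cones. At the two generators of the $i$-th cone, the linear form $\log B_i$ takes the values $(59,236)$, $(236,29)$ and $(29,1)$ for $i=1,2,3$ respectively. By (2), these values are at most those of $\theta\log X$. Hence $B_i\le X^\theta$ for some $i$.

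* If $i=3$, then (23) gives $A(X)\ll X^\epsilon B_3/Q\le X^{\theta+\epsilon}$.
* If $i=2$, note that $B_3/Q=B_2^6/\mathcal E^5\ll X^\theta$, and use (23) again.
* If $i=1$, put $\Delta=DZ^2=YP^2$. Then $\mathcal E=\Delta^{3/5}P^{1/5}\gg\Delta^{59/89}$, so $P\gg\Delta^{28/89}$. By (22),
$$A(X)\ll X^\epsilon\big(\Delta^{15/16}P^{-7/8}+\Delta^{9/8}P^{-47/32}\big)\ll X^\epsilon\big(\Delta^{943/1424}+\Delta^{59/89}\big)\ll X^{\theta+\epsilon}.$$

**Step 4: joining the two ranges.** As a function of $X$, the quantity $\mathcal E$ is a constant multiple of $X^{3/5}$, and $\theta>3/5$. Let $X_*$ be the least $X\ge X_1$ with $\mathcal E\le X^\theta$. For $X\ge X_*$, the error in (21) is $O(X^{\theta+\epsilon})$.

For $X\le2X_*$ we have $A(X)\ll X^{\theta+\epsilon}$. If $X_*>X_1$, this follows from Step 3. If $X_*=X_1$, we may assume $1\le Y\le2$, and (22) gives $A(X)\ll X^\epsilon P\le X^\epsilon\mathcal E\le X^{\theta+\epsilon}$.

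Comparing the two statements at $X_*$ and $2X_*$ gives
$$|c|X_*+|c'|X_*^{5/6}\ll X_*^{\theta+\epsilon}.$$
So a main term of (21) with exponent at most $\theta$ is $O(X^{\theta+\epsilon})$ for $X\ge X_*$. A main term with exponent greater than $\theta$ is $O(X^{\theta+2\epsilon}X_*^{-\epsilon})$ for $X\le X_*$, provided $\epsilon$ is small. Since $A(X)=0$ for $X<X_1$, we conclude that for **all** $X\ge1$,
$$A_{Z,Q}(X)=\langle cX\rangle+\langle c'X^{5/6}\rangle+O\big(X^{\theta+2\epsilon}(Z^\beta Q^2)^{-\epsilon}\big).\tag{24}$$
The retained coefficients are $O((Z^\beta Q^2)^{-\epsilon})$. Thus (24) may be summed absolutely over all dyadic $Z$ and $Q$.

First sum over $Q$ with $Z$ fixed, and compare with (11) as $X\to\infty$. The coefficients of $X$, if retained, sum to zero. The coefficients of $X^{5/6}$, if retained, sum to $\sum_{f\sim Z}C_2(f)f^{-5\beta/6}$. Summing over $Z$ proves the first assertion. The case $Z=1$, $\beta=2$ is (20).

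**Step 5: the case $\beta=2$.** Here only one variable needs to be sieved:
$$\sum_{df^2\le X}a^\circ(d;f,1)=\sum_QA_Q(X),\qquad A_Q(X)=\sum_{n\sim Q}\mu(n)L^\circ_{1,n}[X/n^2].$$
Put $Y=X/Q^2$. By Proposition 7, (21) holds for $A_Q$ with $\mathcal E=X^{3/5}Q^{1/5}$.

Expand as in Step 2 into ranges $m\sim M$, $n\sim N$, where now $N\ge Q$ and $d\le Y_1=X/(MN)^2$. If $N\ge2$, fix $m$, use (R) and (7), and apply Proposition 8 with $k=4$. If $N=1$, use the trivial bound. Either way the range contributes
$$\ll X^\epsilon M\big(Y_1^{7/8}N+Y_1^{5/4}M^{1/8}N^{1/2}\big).$$
This decreases in both $M$ and $N$. Hence
$$A_Q(X)\ll X^\epsilon\big(X^{7/8}Q^{-3/4}+X^{5/4}Q^{-2}\big).$$
If $\mathcal E\gg X^{29/44}$, then $Q\gg X^{13/44}$, and this bound is $O(X^{29/44+\epsilon})$. If $1\le Y\le2$, it is $O(X^\epsilon Q)=O(X^\epsilon\mathcal E)$.

Step 4 therefore applies with $\theta=29/44$. The resulting main terms must agree with those already found. ∎

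## 6. Proofs of the main results

**A fixed resolvent.** By Lemmas 4 and 6, the number of fields in $\mathcal F(\Sigma)$ with $d(K)=d$ and $f(K)\le Z$ is
$$\begin{cases}C_3(d)Z+O_d(Z^{1/2+\epsilon})&\text{if }\delta d\ne-3,\\ Z(c\log Z+c')+O(Z^{1/2+\epsilon})&\text{if }\delta d=-3.\end{cases}\tag{25}$$
Here we use that $|\operatorname{Aut}K|$ is the same for all fields with a given resolvent. The main term comes only from the non-field in (8).

For $d>1$ the fields are neither cyclic nor pure. The number of them with given $d$ and $f$ is then exactly $a^\circ(d;f,1)+b^*(d;f)$, and Lemma 6 gives
$$\sum_{f\le Z}b^*(d;f)=C_3(d)Z+O\big(d^{1/4}Z^{1/2}(dZ)^\epsilon\big).\tag{26}$$

**Proof of Theorem 1.** By (R) and Lemma 6, the terms with $d=1$ in Proposition 9 contribute $O(X^{1/(2\beta)+\epsilon})$. The fields with $d=1$ are excluded if $\delta=-3$. Otherwise, by (25), they number $C_3(1)X^{1/\beta}+O(X^{1/(2\beta)+\epsilon})$. It remains to evaluate
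$$R(X)=\sum_{d>1,\ df^\beta\le X}b^*(d;f).$$

First sum $b^*$ over a box $1<d\le Y$, $f\le Z$, with $Y\le Z\le2Y$. Evaluating this sum by Lemma 5 and by (26) gives
$$\frac1Z\sum_{f\le Z}C_1(f)=\frac1Y\sum_{1<d\le Y}C_3(d)+O(Y^{-1/4+\epsilon}).$$
In particular, the left side varies by $O(Y^{-1/4+\epsilon})$ on $[Y,2Y]$. Summing over dyadic intervals shows that it tends to a limit $\gamma$, and that
$$\sum_{f\le U}C_1(f)=\gamma U+O(U^{3/4+\epsilon}),\qquad\sum_{1<d\le U}C_3(d)=\gamma U+O(U^{3/4+\epsilon}).\tag{27}$$
This proves the continuation of $\mathcal L_1$ and $\mathcal L_3$ stated in §1.

Now let $U=X^{1/(1+\beta)}$. Dirichlet's hyperbola method, with Lemma 5, (26) and (27), gives
$$R(X)=X\sum_{f\le U}\frac{C_1(f)}{f^\beta}+X^{1/\beta}\sum_{1<d\le U}\frac{C_3(d)}{d^{1/\beta}}-\gamma U^2+O\Big(X^\epsilon\big(U^{7/4}+X^{1/2}+X^{\frac1{2\beta}}\big)\Big).$$
The exponent $7/(4+4\beta)$ of $X$ in $U^{7/4}$ is at most $29/(18+13\beta)$ for $\beta\ge2/5$, and at most $1/(2\beta)$ for $\beta\le2/5$. So this error is acceptable, including for the exponent $29/44$ at $\beta=2$.

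For $w>0$ with $w\ne1$, partial summation in (27) gives
$$\sum_{f\le U}\frac{C_1(f)}{f^w}=\frac{\gamma U^{1-w}}{1-w}+\mathcal L_1(w)+O(U^{3/4-w+\epsilon}).$$
The constant $\mathcal L_1(w)$ is omitted if $w\le3/4$. The same holds for $C_3$ and $\mathcal L_3$, once the term $d=1$ is restored when $\delta\ne-3$. Whenever a constant is omitted here, the corresponding power of $X$ is at most $U^{7/4}\le X^\theta$, so that term is also omitted in (3).

If $\beta\ne1$, the multiples of $\gamma U^2$ cancel, because
$$\frac1{1-\beta}+\frac1{1-1/\beta}-1=0.$$
Adding Proposition 9 gives (3).

If $\beta=1$, the two sums equal $\gamma\log U+\gamma_i+O(U^{-1/4+\epsilon})$ for $i=1,3$. Since $U^2=X$ and $\theta=29/31$, we obtain (4). ∎

**Proof of Theorem 2.** Enlarge $S$ to contain the primes dividing $F$. The fields in (1) then form finitely many families with $f(K)=1$. For each family, add (20) to Lemma 5 with $m=1$. ∎

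**Proof of Corollary 3.**

(a) By the conductor–discriminant formula, the Galois closure of a non-cyclic cubic field has discriminant $D^3F^4$. Apply Theorem 1 with $(\alpha,\beta)=(3,4)$, for which $\theta=29/106<5/18$. Cyclic and pure cubic fields contribute $O(X^{1/4}\log X)$ by (25). The constant $\mathcal L_2(10/9)$ is negative, since every $C_2(F)$ is a nonnegative multiple of $\zeta(1/3)<0$ and $C_2(1)\ne0$.

(b) Once the algebras at $2$ and $3$ are fixed, the product of the ramified primes is a constant multiple of $|D|F$. Apply (4), and use (25) for the pure cubic fields.

(c) Apply Theorem 1 with $(\alpha,\beta)=(1,2)$, noting that $29/44=2/3-1/132$. Pure cubic fields contribute $O(X^{1/2}\log X)$.

(d) By class field theory, $\#\mathrm{Cl}(\mathbb Q(\sqrt D))[3]$ is one more than twice the number of cubic fields of discriminant $D$. There are $3X/\pi^2+O(X^{1/2})$ fundamental discriminants of each sign up to $X$. Apply Theorem 2 with $F=1$, noting that $59/89=2/3-1/267$. ∎
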